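\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\mh}{\mathbf{h}}
\newcommand{\mt}{\mathbf{t}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Fano threefolds and Chow motives of K3 surfaces]{Fano threefolds and Chow motives of K3 surfaces with non-symplectic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a complex projective K3 surface. We prove that the Chow motive of $S$ is abelian if the transcendental Hodge structure of $S$ has an endomorphism with square $-1$ or $-3$, or if an automorphism of $S$ of finite order multiplies the symplectic form by a number other than $\pm1$. There is no condition on the Picard number. The main case is a nine-dimensional family of non-isotrivial elliptic surfaces, whose zero-cycles we control by means of a Fano threefold. We give applications to Chow motives of hyperk\"ahler manifolds and to the Hodge conjecture for products of K3 surfaces.
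\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Chow motive of a projective K3 surface $S$. All varieties are complex, and Chow groups and motives have rational coefficients. We write $T(S)\subset H^2(S,\bbQ)$ for the orthogonal complement of the divisor classes. This Hodge structure is irreducible, and its endomorphism algebra $\End(T(S))$ embeds into $\bbC$ by acting on $H^{2,0}(S)$.

\subsection{Abelian motives and K3 surfaces}
The Kuga-Satake construction suggests that the motive of a projective hyperk\"ahler manifold is abelian, that is, comes from abelian varieties. For Andr\'e motives this was proved for K3 surfaces in \cite{An}, and for all known deformation types in \cite{So} and \cite{FFZ}. One of the expected consequences, the Mumford-Tate conjecture, has since been proved for all hyperk\"ahler varieties \cite{IZ}. These results do not produce algebraic cycles. The question for Chow motives, singled out in \cite{So} as the harder one, is open already for K3 surfaces. A recent manuscript \cite{OA2} asserted that the Kuga-Satake correspondence of every K3 surface is algebraic, but it has been withdrawn, and we do not use it.

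The known K3 surfaces with abelian Chow motive have either large Picard number or an extra symmetry. The first group includes all surfaces of Picard number at least $19$, see \cite{Pe}, and certain families of Picard number $16$, see \cite{FF}, \cite{Gu}. The second includes the quotients of Fermat surfaces studied in \cite{LSY}, and two nine-dimensional families with an automorphism of order three that fixes a curve \cite{BL}. In cohomology, a correspondence between the cyclic quartic surfaces and abelian varieties was found by van Geemen \cite[Example 11.3]{vG1}. Our main result treats all non-symplectic symmetries of finite order, except those that change the symplectic form by a sign. For orders three and four the symmetry need only exist on the level of rational Hodge structures.

\begin{thm}\label{thm_main}
Let $S$ be a projective K3 surface that satisfies one of the following conditions:
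\begin{enumerate}
\item the field $\End(T(S))$ contains $\sqrt{-1}$ or $\sqrt{-3}$;
\item some automorphism of $S$ of finite order acts on $H^{2,0}(S)$ by a scalar different from $\pm1$.
\end{enumerate}
Then the Chow motive of $S$ is abelian, and in particular finite-dimensional in the sense of Kimura. In case {\rm(1)} the transcendental motive of $S$ is a direct summand of $\mh^1(A)\otimes\mh^1(E)$, where $E$ is an elliptic curve with complex multiplication and $A$ is an abelian variety of dimension $\frac12\dim T(S)$.
\end{thm}

We prove the theorem in section \ref{sec_proof}. In a moduli space of polarized K3 surfaces, the loci where $\End(T(S))\ne\bbQ$ have dimension at most nine, and nine is attained only for imaginary quadratic fields. The theorem covers all the loci attached to two of these fields. It does not reach the very general K3 surface. Note also that $A$ is the half twist of \cite{vG2}, which is only one factor of the Kuga-Satake variety; we do not prove that the components of the Kuga-Satake class involving the remaining factors are algebraic.

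The proof has two parts. We first replace $S$ by an isogenous surface that is a general member of one of eight explicit families. By a theorem of Huybrechts \cite{Hu}, this does not change the motive; isogenies are used in the same way in \cite{Gu}. The members of seven of the families are dominated by products of curves, which is classical.

The second and main part concerns the remaining family, in which $S$ has an automorphism of order four. For $E=\bbC/\bbZ[i]$ there is an automorphism $g$ of $S\times E$ such that the quotient $(S\times E)/\langle g\rangle$ has no holomorphic $3$-forms. We have to show that its zero-cycles of degree zero vanish. The quotient has Kodaira dimension zero, so it is not covered by rational curves. It is, however, fibred in Kummer surfaces, with two multiple fibres. We replace each Kummer surface by the K3 surface that Inose \cite{In} associated with it, see also \cite{Ku}, \cite{Sh}. The multiple fibres disappear, and the new total space turns out to be a Fano threefold. The model for this step is the argument of Bloch, Kas and Lieberman \cite{BKL}, who replace a genus one fibration on a surface by its Jacobian.

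\subsection{Hyperk\"ahler manifolds}
For a projective hyperk\"ahler manifold $X$, the Hodge structure $T(X)\subset H^2(X,\bbQ)$ is defined as for K3 surfaces.

\begin{cor}\label{cor_hk}
Let $X$ be a projective hyperk\"ahler manifold of ${\rm K3}^{[k]}$-type such that $\End(T(X))$ contains $\sqrt{-1}$ or $\sqrt{-3}$. Assume that the Picard number of $X$ is at least four or, more generally, that $X$ is birational to a smooth projective moduli space of stable twisted sheaves on a K3 surface. Then the Chow motive of $X$ is abelian.
\end{cor}
\begin{proof}
The first assumption implies the second by \cite{PM}. Let $M$ be the moduli space and $S$ the K3 surface. The rational Hodge structures $T(S)$ and $T(X)$ are isomorphic, so the motive of $S$ is abelian by Theorem \ref{thm_main}. The motives of $X$ and $M$ are isomorphic by \cite{Ri}. By \cite[Theorem 0.1]{Bu}, the latter is a summand of a sum of Tate twists of motives of powers of $S$.
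\end{proof}

\subsection{The Hodge conjecture}
Rational Hodge isometries between K3 surfaces are algebraic by \cite{Bus}, \cite{Hu}. For the surfaces in part (1) of the theorem we obtain all morphisms of Hodge structures, whether or not they respect the intersection form.

\begin{cor}\label{cor_hodge}
Let $S$ satisfy condition {\rm(1)} of Theorem \ref{thm_main}. Then the Hodge conjecture holds for $S\times S'$, where $S'$ is any projective K3 surface.
\end{cor}
\begin{proof}
It is enough to show that any non-zero morphism of Hodge structures $T(S)\to T(S')$ is algebraic. Such a morphism is an isomorphism, so $S'$ satisfies (1) with the same field. By Proposition \ref{prop_isog} we may assume that both surfaces belong to the same family from section \ref{sec_fam}. Then we apply part (3) of Proposition \ref{prop_half}.
\end{proof}

The next statement, and only this one, depends on the theorem of the preprint \cite{OA1} that the Hodge conjecture holds for abelian varieties of CM type.

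\begin{cor}\label{cor_cm}
Let $S_1,\ldots,S_r$ be K3 surfaces with commutative Mumford-Tate groups that satisfy condition {\rm(1)}, and let $B$ be an abelian variety of CM type. Then the Hodge conjecture holds for $S_1\times\ldots\times S_r\times B$.
\end{cor}
\begin{proof}
By the construction in Proposition \ref{prop_half}, the abelian variety $A_j$ attached to $S_j$ satisfies $H^1(A_j,\bbQ)\subset T(S_j)\otimes H^1(E_j,\bbQ)(1)$. Hence it is of CM type. So the motive of the product is a summand of a sum of Tate twists of motives of abelian varieties of CM type, and \cite{OA1} applies.
\end{proof}

\subsection{Organization of the paper}
Section \ref{sec_mot} collects the facts about Chow motives that we need. In section \ref{sec_k3} we introduce the eight families and reduce the theorem to their general members. In section \ref{sec_fano} we construct the Fano threefold and derive a relation between zero-cycles, Proposition \ref{prop_rel}. In section \ref{sec_main} we turn this relation into a statement about motives and prove Theorem \ref{thm_main}.

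\section{Chow motives and zero-cycles}\label{sec_mot}

\subsection{Abelian motives}\label{sec_ab}
We denote by $\mh(X)$ the Chow motive of a smooth projective variety $X$, with the convention that morphisms $\mh(X)\to\mh(Y)(r)$ are the elements of $\CH^{\dim X+r}(X\times Y)$. A motive is called abelian if it is a summand of a sum of Tate twists of motives of abelian varieties. Motives of curves are abelian, and the summands of $\mh^1(C)$ for a curve $C$ have the form $\mh^1(A)$ with $A$ an abelian variety. By the blow-up and projection formulas, a surface that is rationally dominated by a product of curves has abelian motive.

Abelian motives are finite-dimensional, so their homologically trivial endomorphisms are nilpotent \cite[Proposition 7.5]{Ki}. By the Cayley-Hamilton theorem, it follows that an endomorphism of an abelian motive is invertible as soon as it is invertible in cohomology. We will also use that a motive over $\bbC$ whose Chow groups vanish is zero \cite[Lemma 1]{GG}.

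\subsection{Transcendental motives}
The motive of a surface $S$ has a summand $\mt(S)$, the transcendental motive, see \cite{KMP}. Its cohomology is $T(S)$, and its only non-zero Chow group is the Albanese kernel in $\CH_0(S)$. For a K3 surface, the complementary summand is a sum of Tate motives, and $\mt(S)$ is cut out by the projector
$$
\pi_S=\Delta_S-o\times S-S\times o-\sum_j e_j\times e_j^\vee .
$$
Here $o$ is the class of any point on a rational curve in $S$, and $e_j$, $e_j^\vee$ are dual bases of $\mathrm{Pic}(S)_\bbQ$. This projector is equal to its transpose and commutes with the automorphisms of $S$.

\begin{lem}\label{lem_absurf}
Let $B$ be an abelian surface and $e\in\CH^2(B\times B)$. The action of $e$ on the Albanese kernel of $B$ is bijective if $e$ is non-zero on $H^{2,0}(B)$, and nilpotent otherwise.
\end{lem}
\begin{proof}
The correspondence $e$ induces an endomorphism of the abelian motive $\mt(B)$. Since $T(B)$ is irreducible, in cohomology this endomorphism is invertible in the first case and zero in the second. We conclude by section \ref{sec_ab}.
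\end{proof}

\subsection{Summands of threefolds}
The following lemma is a standard application of the argument of Bloch and Srinivas \cite{BS}; compare \cite{GG}.

\begin{lem}\label{lem_three}
Let $W$ be a smooth projective threefold, and let $\pi\in\CH^3(W\times W)$ be a projector equal to its transpose. Assume that $\pi$ acts as zero on $\CH_0(W)$ and on $H^j(W,\bbQ)$ for $j\neq3$. Then the motive $\bfQ=(W,\pi)$ is isomorphic to $\mh^1(A)(-1)$ for an abelian variety $A$.
\end{lem}
\begin{proof}
By \cite{BS}, the class $\pi$ is supported on the product of a divisor with $W$. Let $\Sigma$ be a resolution of this divisor. Then $\pi$ factors through $\mh(\Sigma)$, so $\bfQ$ is a summand of $\mh(\Sigma)$. Since $\pi$ is symmetric, we have $\bfQ\simeq\bfQ^\vee(-3)$, so $\bfQ$ is also a summand of $\mh(\Sigma)(-1)$. Hence the identity of $\bfQ$ factors through the composition
$$
\mh(\Sigma)(-1)\to\bfQ\to\mh(\Sigma).
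$$
This composition is a one-cycle on $\Sigma\times\Sigma$. It therefore factors through $\mh(C)(-1)$, where $C$ is the normalization of the support of the cycle. Thus $\bfQ(1)$ is a summand of $\mh(C)$, and in particular it is abelian. The composition $\bfQ(1)\to\mh^1(C)\to\bfQ(1)$ is the identity in cohomology, hence invertible. So $\bfQ(1)$ is a summand of $\mh^1(C)$.
\end{proof}

\section{K3 surfaces with a non-symplectic automorphism}\label{sec_k3}

\subsection{The families}\label{sec_fam}
For each $n$ in the table below, we consider the minimal models $S$ of the surfaces given by the corresponding equation. The automorphism $\sigma$ of order $n$ is described by the image of $(x,y,t)$, and $\zeta=e^{2\pi i/n}$. These surfaces are well known, see \cite{AST}, \cite{AS}, \cite{Ko}. The last column is explained in the proof of Lemma \ref{lem_open}.
$$
\begin{array}{c|l|l|c}
n & \text{equation} & \sigma & \text{moduli}\\ \hline
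3 & y^2=x^3+b(t),\ \deg b=12 & (\zeta x,y,t) & 13-4\\
4 & y^2=x^3+F(t^2)x+tG(t^2),\ \deg F=4,\ \deg G=5 & (-x,iy,-t) & 11-2\\
5 & y^2=f(x)+t^5,\ \deg f=6 & (x,y,\zeta t) & 7-3\\
7 & y^2=x^3+ax+b+t^7(cx+d) & (x,y,\zeta t) & 4-2\\
11 & y^2=x^3+ax+b+dt^{11} & (x,y,\zeta t) & 3-2\\
13 & y^2=x^3+t^5x+t & (\zeta^5x,\zeta y,\zeta^2t) & 0\\
17 & y^2=x^3+t^7x+t^2 & (\zeta^7x,\zeta^2y,\zeta^2t) & 0\\
19 & y^2=x^3+t^7x+t & (\zeta^7x,\zeta y,\zeta^2t) & 0
\end{array}
$$
We restrict the coefficients to a dense Zariski-open set over which these surfaces form a smooth projective family of K3 surfaces, and we call it the $n$-th family. Its members are double planes for $n=5$, and elliptic surfaces over the $t$-line otherwise. For $n=4$ we view $F$ and $G$ as binary forms of degrees $4$ and $5$ in variables $s_0,s_1$, where $s_1/s_0=t^2$, and we require in addition that
\begin{equation}\label{eqn_coprime}
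F \text{ and } s_0s_1G \text{ have no common factor.}
\end{equation}
The symplectic form is $dx\wedge dt/y$. The automorphism $\sigma$ multiplies it by a primitive $n$-th root of unity, which we denote by $\varepsilon$. For $n=4$ we have $\varepsilon=-i$.

\begin{lem}\label{lem_large}
For $n\ge5$ the members of the $n$-th family have abelian motives.
\end{lem}
\begin{proof}
For $n=5,7,11$ the equation has the form $y^2=f_0(x)+t^nf_1(x)$. Let $C$ be a cover of the $x$-line on which there are functions $r_1,r_2$ with $r_1^2=f_0$ and $r_2^n=f_0/f_1$. Let $C'$ be the curve $Y^2=1+U^n$. Then $y=r_1Y$, $t=r_2U$ defines a dominant rational map $C\times C'\dashrightarrow S$. For $n=13,17,19$ the equation has four monomials and $S$ is dominated by a Fermat surface \cite{LSY}, which in turn is dominated by a product of Fermat curves \cite{SK}.
\end{proof}

\subsection{Periods}
Let $K=\bbQ(\varepsilon)\subset\bbC$, let $K_0$ be its maximal real subfield, and put
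$$
m=\left\lfloor 21/[K:\bbQ]\right\rfloor .
$$
Suppose that an isometry of a rational quadratic space is annihilated by the $n$-th cyclotomic polynomial $\Phi_n$. Letting $\varepsilon$ act by this isometry, we get a $K$-vector space with a unique Hermitian form $h$ such that the given bilinear form is $\mathrm{Tr}_{K/\bbQ}\circ h$.

We will say that a Hermitian space of dimension $r$ is of K3 type if its signature is $(1,r-1)$ at the given embedding of $K$, and $(0,r)$ at the other infinite places. Suppose that the quadratic space lies in the second cohomology of a projective K3 surface, contains the transcendental part and is orthogonal to an ample class, and that the isometry multiplies the symplectic form by $\varepsilon$. Then the Hermitian space is of K3 type by the Hodge index theorem, and its dimension is at most $m$.

Fix a member $S_0$ of the $n$-th family. The above applies to $V=\ker\Phi_n(\sigma^*)\subset H^2(S_0,\bbQ)$, because $V$ is orthogonal to a $\sigma$-invariant ample class. Let
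$$
\bbB=\{[\omega]\in\bbP(V\otimes_\bbQ\bbC)\mid \sigma^*\omega=\varepsilon\omega,\ (\omega,\bar\omega)>0\}.
$$
This is a complex ball of dimension $\dim_KV-1$. We mark the members near $S_0$ by parallel transport. Their periods then lie in $\bbB$.

\begin{lem}\label{lem_open}
We have $\dim_KV=m$, and the periods of the members near $S_0$ cover a non-empty open subset of $\bbB$.
\end{lem}
\begin{proof}
By the local Torelli theorem, two members near $S_0$ with the same period are related by an isomorphism compatible with the markings. This isomorphism commutes with $\sigma$, because automorphisms of a K3 surface act faithfully on cohomology. It also preserves the classes of the fibre and of the zero section, or the polarization of degree two if $n=5$.

For $n\neq5$ the isomorphism is therefore a projective change of $t$ followed by a rescaling of $x$ and $y$. These transformations depend on four parameters. For $n=4,7,11$ the change of $t$ has to commute with a non-trivial rotation, which leaves two parameters. For $n=5$ the isomorphism comes from a projective transformation of the plane commuting with $\sigma$. It changes $f$ by an affine substitution and a scalar factor, which gives three parameters.

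It follows that the generic rank of the period map is at least the number in the last column of the table. In each row this number equals $m-1$. Since $\dim\bbB\le m-1$, both claims follow.
\end{proof}

\subsection{Isogenies}
We use two classical facts about Hermitian forms, see \cite[Chapter 10]{Sc}. By Landherr's theorem, a Hermitian space over $K$ is determined by its dimension, its signatures, and its determinant in $K_0^\times/\mathrm{N}(K^\times)$. By Jacobson's theorem, if $K_0=\bbQ$ it is determined by the underlying quadratic space.

\begin{prop}\label{prop_isog}
Let $S'$ be a projective K3 surface. Assume either that $n\in\{3,4\}$ and $\End(T(S'))$ contains a primitive $n$-th root of unity, or that $n\ge5$ is a prime dividing the order of the action on $H^{2,0}(S')$ of an automorphism of finite order. Then $\mh(S')\simeq\mh(S)$ for a member $S$ of the $n$-th family.
\end{prop}
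\begin{proof}
In both cases $\End(T(S'))$ contains a primitive $n$-th root of unity. Since $\dim T(S')\le21$, the number $n$ occurs in the table. Choose the root of unity that acts on $H^{2,0}(S')$ by $\varepsilon$. It is an isometry, because its product with its adjoint acts trivially on $H^{2,0}(S')$. Thus $T(S')$ is a Hermitian space of K3 type, of dimension $r\le m$. We claim that it embeds isometrically into $V$.

{\it Case 1.} Assume that $r<m$. Add to $T(S')$ a diagonal Hermitian space $\langle-1,\ldots,-1,\delta\rangle$ of dimension $m-r$, where $\delta\in K_0^\times$ is chosen so that the sum has the same determinant as $V$. Comparing signs, we see that $\delta$ is totally negative. So the sum has the same signatures as $V$, and is isomorphic to $V$ by Landherr's theorem.

{\it Case 2.} Assume that $r=m$ and $n\in\{3,4\}$, so that $m=10$. Write $K=\bbQ(\sqrt{-d})$. As a quadratic space, $T(S')$ is a sum of ten multiples of the norm form $\langle1,d\rangle$, so its determinant is a square. Its orthogonal complement in $H^2(S',\bbQ)$ then has dimension two and determinant $-1$, so it is a hyperbolic plane. The same applies to $V\subset H^2(S_0,\bbQ)$. By Witt cancellation $T(S')$ and $V$ are isomorphic as quadratic spaces, and by Jacobson's theorem also as Hermitian spaces.

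{\it Case 3.} Assume that $r=m$ and $n\ge5$. Some power $\gamma$ of the given automorphism has order a power of $n$, and acts on $H^{2,0}(S')$ with order $n^j$, $j\ge1$. Let $L=\ker\Phi_{n^j}(\gamma^*)\subset H^2(S',\bbZ)$. A power of $\gamma^*$ makes $L$ a $\bbZ[\varepsilon]$-module such that $L_\bbQ$ is a Hermitian space of K3 type containing $T(S')$. Its dimension is at most $m$, so $L_\bbQ=T(S')$.

The orthogonal projector onto $L_\bbQ$ is a polynomial in $\gamma^*$ with coefficients in $\bbZ[1/n]$. Hence $L[1/n]$ is unimodular. As $K$ is unramified away from $n$, the lattice $L[1/n]$ is also self-dual for $h$. So at every finite place of $K_0$ not dividing $n$, the determinant of $T(S')$ is represented by a unit, and is therefore a local norm. The same argument applies to $V$. The ratio of the two determinants is totally positive, and $K_0$ has only one place dividing $n$. By the product formula the ratio is a norm at all places, and by Hasse's theorem it is a global norm. Landherr's theorem gives $T(S')\simeq V$. This proves the claim.

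An embedding $T(S')\subset V$ sends $H^{2,0}(S')$ to a point of $\bbB$. By real approximation, the group of $K$-linear isometries of $V$ is dense in $\mathrm{U}(1,m-1)$, and the latter group acts transitively on $\bbB$. So we can choose the embedding in such a way that this point lies in the open set of Lemma \ref{lem_open}. It is then the period of a member $S$ of the family. The smallest rational subspace whose complexification contains the period is, on the one hand, the image of $T(S')$, and on the other hand $T(S)$. We get a Hodge isometry $T(S')\simeq T(S)$. By Witt's theorem it extends to a Hodge isometry $H^2(S',\bbQ)\simeq H^2(S,\bbQ)$. According to \cite[Theorem 0.2]{Hu}, two projective K3 surfaces related by such an isometry have isomorphic Chow motives.
\end{proof}

\section{A Fano threefold}\label{sec_fano}

\subsection{The setting and the statement}\label{sec_set}
In this section $n$ is $3$ or $4$, and $S$ is a member of the $n$-th family. We denote by $S_t$ the fibre of the elliptic fibration over $t$, and by $0_t$ its origin. Let $E$ be the elliptic curve with automorphism $\tau$ given by
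\begin{align*}
y^2&=x^3+1, & \tau(x,y)&=(\varepsilon x,y) && \text{if } n=3,\\
y^2&=x^3+x, & \tau(x,y)&=(-x,-iy) && \text{if } n=4.
\end{align*}
In both cases $\tau$ multiplies $dx/y$ by $\varepsilon$. Let $W=S\times E$ and $g=\sigma\times\tau$. The threefold $W$ is fibred over the $t$-line, with fibres $W_t=S_t\times E$.

\begin{prop}\label{prop_rel}
For all but finitely many $t$, every zero-cycle $c$ in the Albanese kernel of $W_t$ satisfies
$$
\sum_{j=0}^{n-1}g^j_*c=0\quad\text{in } \CH_0(W).
$$
\end{prop}

For $n=3$ the relation already holds in the fibre. Indeed, $g$ preserves $W_t$ and multiplies its $2$-form by $\varepsilon^2$. By Lemma \ref{lem_absurf}, the projector $\frac13(1+g+g^2)$ is nilpotent on the Albanese kernel, hence zero on it.

For $n=4$ the automorphism $g$ exchanges the fibres $W_t$ and $W_{-t}$, and a global argument is needed. We assume that $n=4$ for the rest of the section, and complete the proof in section \ref{sec_relproof}.

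\subsection{Rational connectedness}
Consider the binary form $D=4F^3+27s_0s_1G^2$ of degree $12$. In the weighted projective space $\bbP(1,1,2,3,6)$ with coordinates $s_0,s_1,\xi,\eta,z$, let $Y$ be the hypersurface of degree $12$ defined by the vanishing of
\begin{equation}\label{eqn_Y}
\Theta=z(\eta^2-\xi^3+48F\xi-z)-1024D.
\end{equation}

\begin{lem}\label{lem_rc}
The threefold $Y$ is irreducible and rationally connected.
\end{lem}
\begin{proof}
Put $P=\xi^3-48F\xi$, and let $\hat Y\subset\bbC^5$ be the affine cone over $Y$. Completing the square in $z$ shows that $\hat Y$ is the double cover of $\bbC^4$ branched along $(\eta^2-P)^2-4096D$. This polynomial is monic and separable in $\eta$, hence has no multiple factors. So $\hat Y$ is irreducible and normal.

We claim that the Hessian of $\Theta$ has rank at least two at every singular point of $\hat Y$ other than the origin. If $z\ne0$ at this point, then $\eta=0$, and the principal minor for the variables $z,\eta$ equals $-4z\neq0$. If $z=0$, then $D=0$ and $\eta^2=P$. In this case the principal minors for $z,\eta$ and for $z,\xi$ are $-4\eta^2$ and $-(\partial P/\partial\xi)^2$. If both vanish, then $P=\partial P/\partial\xi=0$, which forces $\xi=F=0$. Together with $D=0$ and (\ref{eqn_coprime}), this gives $s_0=s_1=0$, so the point is the origin. The claim follows.

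Near such a point, $\hat Y$ therefore has an analytic equation $u_1u_2=f(u_3,u_4,u_5)$, where $f\ne0$ by normality. Restricting $f$ to a general line exhibits this singularity as the total space of a deformation of a Du Val singularity of type $A$. It is rational by \cite{El}, and being Gorenstein it is canonical.

The group $\bbC^*$ acts freely on $\hat Y$ outside the locus $s_0=s_1=0$, which has codimension two in $\hat Y$. Hence $Y$ is locally the quotient of a variety with canonical singularities by a finite group acting freely in codimension one. It follows that $Y$ has log terminal singularities, and that the adjunction formula holds: the canonical sheaf is $\mathcal{O}_Y(12-13)$. Thus $Y$ is a log terminal Fano variety. Such varieties are rationally connected by \cite{Zh}.
\end{proof}

\subsection{The correspondence}
We write $(x_1,y_1,t)$ for the coordinates on $S$ and $(x_2,y_2)$ for those on $E$. With $a=F(t^2)$ and $b=tG(t^2)$, we have
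$$
y_1^2=x_1^3+ax_1+b,\qquad y_2^2=x_2^3+x_2.
$$
We work in the chart $s_0=1$, $s_1=s$ of $Y$, and regard $Y$ as fibred over the $s$-line. Note that $D(t^2)=4a^3+27b^2$.

Let $\psi\colon Z\to W$ be the triple cover obtained by adjoining a function $v$ with $v^3=y_2/y_1$. Since $y_2$ has simple zeros, $Z$ and its general fibre $Z_t$ are irreducible. The automorphism $g$ changes the sign of $y_2/y_1$, and we lift it to $Z$ by $v\mapsto-v$.

The next lemma is the construction of Inose's surface, as in \cite{In}, \cite{Ku}, \cite{Sh}. We give the computation because we need to keep track of $g$.

\begin{lem}\label{lem_corr}
There exists a dominant rational map $\varphi\colon Z\dashrightarrow Y$ with the following properties:
\begin{enumerate}
\item $\varphi^*s=t^2$ and $\varphi\circ g=\varphi$;
\item on a general fibre $Z_t$ we have
$$
\varphi^*\Big(\frac{d\xi\wedge dz}{\eta z}\Big)=\pm\,\psi^*\Big(\frac{dx_1\wedge dx_2}{y_1y_2}\Big).
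$$
\end{enumerate}
\end{lem}
\begin{proof}
Put $x=v^2x_1$, $w=x-x_2$, $\alpha=av^4$ and $\beta=bv^6$. On $Z$ we have $v^6y_1^2=y_2^2$. This says that the polynomial
\begin{align*}
R&=v^6(x_1^3+ax_1+b)-(x_2^3+x_2)\\
&=3wx^2+(\alpha-1-3w^2)x+w^3+w+\beta
\end{align*}
vanishes. Let $u=6wx+\alpha-1-3w^2$ be the derivative of the second expression with respect to $x$. Then $u^2$ is the discriminant of that expression:
\begin{equation}\label{eqn_quartic}
u^2=-3w^4-6(\alpha+1)w^2-12\beta w+(\alpha-1)^2.
\end{equation}
We view (\ref{eqn_quartic}) as a curve over the field $\mathsf{k}=\bbC(t,v)$, with the rational point $O$ given by $(w,u)=(0,\alpha-1)$.

The $\mathrm{SL}_2$-invariants of a quartic $\sum c_jw^j$ are
\begin{align*}
I&=12c_4c_0-3c_3c_1+c_2^2,\\
J&=72c_4c_2c_0+9c_3c_2c_1-27c_4c_1^2-27c_3^2c_0-2c_2^3.
\end{align*}
For (\ref{eqn_quartic}) we find $I=144\alpha$ and $J=432(4\alpha^3+27\beta^2+4)$. The discriminant is a multiple of $4I^3-J^2$, which does not vanish at $v=0$. So the curve has genus one.

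Over the algebraic closure of $\mathsf{k}$, an element of $\mathrm{SL}_2$ brings the quartic to the form $w^3-\frac{I}{3}w-\frac{J}{27}$, and it preserves the differential $dw/u$. Composing with a translation, we obtain functions $X_1,X_2$ that identify our curve with the Weierstrass curve
\begin{equation}\label{eqn_weier}
X_2^2=X_1^3-48\alpha X_1-16(4\alpha^3+27\beta^2+4),
\end{equation}
in such a way that $O$ becomes the origin and $dX_1/X_2=dw/u$. An elliptic curve has no non-trivial automorphisms preserving the origin and a non-zero differential. Hence $X_1$ and $X_2$ are unique, and in particular defined over $\mathsf{k}$.

The automorphism $g$ preserves the field $\mathsf{k}$. It fixes $\alpha$ and $u$, and changes the signs of $v$, $\beta$ and $w$. So it preserves the point $O$ and the coefficients of (\ref{eqn_weier}), and changes the sign of $dw/u$. By uniqueness, $g^*X_1=X_1$ and $g^*X_2=-X_2$. Consequently the functions
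$$
s=t^2,\qquad \xi=X_1/v^2,\qquad \eta=X_2/v^3,\qquad z=-64/v^6
$$
on $Z$ are $g$-invariant. We have $4\alpha^3+27\beta^2=Dv^{12}$, so dividing (\ref{eqn_weier}) by $v^6$ gives
$$
\eta^2=\xi^3-48F\xi+1024D/z+z.
$$
This is the equation $\Theta=0$. We have thus defined a map $\varphi$ that satisfies (1).

Now fix $t$. From the definitions of $\xi$, $\eta$ and $z$ we get
$$
\frac{d\xi\wedge dz}{\eta z}=-6\,\frac{dX_1\wedge dv}{X_2}=-6\,\frac{dw\wedge dv}{u}.
$$
Up to sign, $dw\wedge dv/u$ is the residue along $R=0$ of the form
$$
\frac{dx\wedge dw\wedge dv}{R}=-\frac{v^2\,dx_1\wedge dx_2\wedge dv}{R}.
$$
In the coordinates $x_1,x_2,v$ we have $\partial R/\partial v=6v^5y_1^2=6v^2y_1y_2$. So the residue equals $\pm\,dx_1\wedge dx_2/(6y_1y_2)$. This proves (2). It also shows that $\varphi$ is generically finite on $Z_t$, hence dominant.
\end{proof}

\subsection{Proof of Proposition \ref{prop_rel}}\label{sec_relproof}
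We replace $Z$ and $Y$ by smooth projective models on which $\psi$, $\varphi$, $s$ and the action of $g$ on $Z$ are regular. For general $t$, the restrictions $\psi_t\colon Z_t\to W_t$ and $\varphi_t\colon Z_t\to Y_{t^2}$ are generically finite morphisms of smooth irreducible surfaces. Consider the correspondences
$$
e=\psi_*\varphi^*\varphi_*\psi^*\ \text{ on } W,\qquad
e_t=\psi_{t*}\varphi_t^*\varphi_{t*}\psi_t^*\ \text{ on } W_t,
$$
and let $\iota\colon W_t\to W$ be the inclusion.

The preimage of a general point of $Y_{t^2}$ under $\varphi$ has one part in $Z_t$ and one part in $Z_{-t}$. By part (1) of Lemma \ref{lem_corr}, the second part is the image of the first under $g$. Since the points of any dense open subset generate $\CH_0(W_t)$, we obtain
\begin{equation}\label{eqn_e}
e\circ\iota_*=(1+g_*)\circ\iota_*\circ e_t\quad\text{on }\CH_0(W_t).
\end{equation}
By Lemma \ref{lem_rc} we have $\CH_0(Y)=\bbQ$, so $e$ annihilates the zero-cycles of degree zero.

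On the other hand, let $\omega$ be the holomorphic $2$-form on $W_t$. By part (2) of Lemma \ref{lem_corr}, the form $\psi_t^*\omega$ is the pull-back of a rational $2$-form on $Y_{t^2}$. The latter is a multiple of the trace of $\psi_t^*\omega$, so it is holomorphic. Hence
$$
e_t(\omega)=3\deg(\varphi_t)\,\omega\ne0.
$$
By Lemma \ref{lem_absurf}, $e_t$ acts bijectively on the Albanese kernel of $W_t$. So any cycle $c$ in this kernel has the form $e_t(c')$ with $c'$ of degree zero, and (\ref{eqn_e}) gives $(1+g_*)\iota_*c=0$. Applying $1+g_*^2$, we get the required relation.\qed

\section{Motives of K3 surfaces}\label{sec_main}

\subsection{The half twist}
We return to the setting of section \ref{sec_set}, with $n=3$ or $n=4$. Let $\bfN=\mh^1(E)$ be the summand of $\mh(E)$ on which the automorphism $-1$ of $E$ acts as $-1$. Its projector $\pi_E$ is symmetric and commutes with $\tau$, and $\bfN^\vee\simeq\bfN(1)$. Define
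$$
\bfQ_S=(\mt(S)\otimes\bfN)^g .
$$
This is the summand of $\mh(W)$ given by the composition of $\pi_S\otimes\pi_E$ with the average of the powers of $g$. Its projector is symmetric. Up to a Tate twist, its cohomology is the half twist of $T(S)$ in the sense of \cite{vG2}.

\begin{prop}\label{prop_half}
Let $n\in\{3,4\}$, and let $S$ be a member of the $n$-th family. Then:
\begin{enumerate}
\item $\bfQ_S\simeq\mh^1(A)(-1)$ for an abelian variety $A$ of dimension $\frac12\dim T(S)$;
\item $\mt(S)$ is a direct summand of $\mh^1(A)\otimes\mh^1(E)$;
\item if $S'$ is another member of the same family, then every morphism of Hodge structures $T(S)\to T(S')$ is induced by an algebraic cycle.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The zero section is a rational curve, so $[0_t]=o$. For $p\in S_t$ and $q\in E$, the projector $\pi_S\otimes\pi_E$ therefore sends the point $(p,q)$ to the cycle $([p]-[0_t])\times([q]-[0])$. This cycle lies in the Albanese kernel of $W_t$. The points of general fibres generate $\CH_0(W)$. Hence Proposition \ref{prop_rel} shows that the projector of $\bfQ_S$ annihilates $\CH_0(W)$, and Lemma \ref{lem_three} applies.

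On both $T(S)$ and $H^1(E,\bbQ)$ the automorphism has the eigenvalues $\varepsilon$ and $\varepsilon^{-1}$, with equal multiplicities. So the cohomology of $\bfQ_S$ has the same dimension as $T(S)$, which gives the dimension of $A$.

(2) We first check that $\Phi_n(\sigma^*)=0$ on $\mt(S)$. Let $H$ be the group generated by $\sigma$ if $n=3$, and by $\sigma^2$ if $n=4$. It preserves the fibres, and on a smooth fibre $S_t$ the sum of the translates of a point under $H$ is linearly equivalent to $|H|\cdot0_t$. So the Chow groups of $\mt(S)^H$ vanish. Hence $\mt(S)^H=0$, which is the required identity. We may now identify the subalgebra of $\End(\mt(S))$ generated by $\sigma^*$ with $K$, sending $\sigma^*$ to $\varepsilon$.

Consider the composition
\begin{equation}\label{eqn_trace}
\mt(S)\longrightarrow\bfQ_S\otimes\bfN^\vee\longrightarrow\mt(S).
\end{equation}
The first map is the coevaluation of $\bfN$ followed by the projection onto $\bfQ_S$. The second is the inclusion of $\bfQ_S$ followed by the evaluation. The composition is the partial trace over $\bfN$ of the averaging projector. The cohomology of $\bfN$ is odd, so the categorical trace of $(\tau^*)^j$ is $-(\varepsilon^j+\varepsilon^{-j})$. Since $\varepsilon^2\ne1$, the composition equals
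$$
-\frac1n\sum_{j=0}^{n-1}(\varepsilon^j+\varepsilon^{-j})\,\varepsilon^j=-1.
$$
Thus $\mt(S)$ is a summand of $\bfQ_S\otimes\bfN^\vee\simeq\mh^1(A)\otimes\mh^1(E)$.

(3) Let $f\colon T(S)\to T(S')$ be a morphism of Hodge structures. The difference $f\sigma^*-\sigma^*f$ vanishes on $H^{2,0}(S)$, hence it is zero. So $f\otimes1$ commutes with $g$, and restricts to a morphism from the cohomology of $\bfQ_S$ to that of $\bfQ_{S'}$. By (1), this is a morphism between the first cohomology groups of two abelian varieties. It therefore lifts to a morphism $\bfQ_S\to\bfQ_{S'}$. The resulting composition
$$
\mt(S)\longrightarrow\bfQ_S\otimes\bfN^\vee\longrightarrow\bfQ_{S'}\otimes\bfN^\vee\longrightarrow\mt(S')
$$
induces $-f$ in cohomology, by the computation of (\ref{eqn_trace}).
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}\label{sec_proof}
Assume that $S$ satisfies (1). Then $\End(T(S))$ contains a primitive $n$-th root of unity with $n=4$ or $n=3$. By Proposition \ref{prop_isog}, we have $\mh(S)\simeq\mh(S_1)$ for a member $S_1$ of the $n$-th family. By Proposition \ref{prop_half}, the motive $\mt(S_1)$ is a summand of $\mh^1(A)\otimes\mh^1(E)$. Hence $\mh(S_1)$ and $\mh(S)$ are abelian.

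The isomorphism of motives and its inverse induce morphisms between $\mt(S)$ and $\mt(S_1)$ that are mutually inverse in cohomology. By section \ref{sec_ab} these morphisms are isomorphisms. This proves the last assertion of the theorem.

Assume now that $S$ satisfies (2). The order of the action of the automorphism on $H^{2,0}(S)$ is at least three. If it is divisible by $3$ or $4$, then $S$ satisfies (1). Otherwise it is divisible by a prime $n\ge5$. Then $\mh(S)$ is isomorphic to the motive of a member of the $n$-th family by Proposition \ref{prop_isog}, and this motive is abelian by Lemma \ref{lem_large}.\qed

\end{document}
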